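\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\e{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Infinitely many minimal hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension $n+1\geq 3$ contains infinitely many connected, closed, embedded minimal hypersurfaces that are smooth outside a set of codimension seven. The metric is arbitrary. For all large $\Lambda$, at least $c\Lambda^n$ of them have area at most $\Lambda$. When $n+1\leq 7$ we also prove that the areas of the connected minimal hypersurfaces are unbounded.
\end{abstract}

\maketitle

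\section{Introduction}

By the min-max theory of Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS}, every closed Riemannian manifold $(M^{n+1},g)$ with $n\geq 2$ carries a minimal hypersurface that is smooth and embedded away from a set of dimension at most $n-7$. Yau \cite{Y} conjectured that a closed three-manifold always has infinitely many minimal surfaces, and the same question can be asked for every $n$.

Marques and Neves \cite{MN} answered it for manifolds in which any two minimal hypersurfaces meet, such as those of positive Ricci curvature. Their main theorem says that for $2\leq n\leq 6$ there are either infinitely many minimal hypersurfaces or $n+1$ disjoint ones, and they note that it has a counterpart in higher dimensions. For $2\leq n\leq 6$, generic metrics were treated by Irie, Marques and Neves \cite{IMN}, and all metrics by Song \cite{So}. Song cuts the manifold along stable hypersurfaces and attaches cylinders, using smooth foliations of their neighborhoods. For $n\geq 7$, where the hypersurfaces may be singular, Li \cite{Li} proved the conjecture for generic metrics. To our knowledge the case of an arbitrary metric has remained open. We settle it here in a quantitative form.

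A {\em minimal hypersurface} will mean the closure $\Sigma$ of a smooth embedded hypersurface of finite area $|\Sigma|$ and finite Morse index, which is stationary as a varifold and whose singular set has Hausdorff dimension at most $n-7$. It is smooth when $n\leq 6$. Let $\M(\Lambda,p)$ be the set of {\em connected} minimal hypersurfaces with area at most $\Lambda$ and index at most $p$. Let $\omega_p(M)$ be the $p$-width of \cite{MN}. We always take $M$ connected.

Our main result is:

\subsection{Main Theorem}\label{main}
{\em Let $(M^{n+1},g)$ be a closed Riemannian manifold with $n\geq 2$. For every $p\in\mathbb N$ and every $\Lambda>\omega_p(M)$,
$$\sum_{\Sigma\in\M(\Lambda,p)}\left\lceil\frac{\Lambda}{|\Sigma|}\right\rceil\geq p.$$}

Since $\omega_p(M)$ grows only like $p^{1/(n+1)}$, we obtain:

\subsection{Corollary}\label{yau}
{\em Every closed Riemannian manifold of dimension at least three contains infinitely many connected minimal hypersurfaces.}

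\subsection{Corollary}\label{count}
{\em Let $N(\Lambda)\leq\infty$ be the number of connected minimal hypersurfaces of area at most $\Lambda$. There are positive constants $c(M,g)$ and $c(n)$ such that $N(\Lambda)\geq c(M,g)\Lambda^n$ for all large $\Lambda$, and
$$\limsup_{\Lambda\to\infty}\frac{N(\Lambda)}{\Lambda^{n+1}}\geq\frac{c(n)}{\vol(M)^n}.$$}

When any two minimal hypersurfaces meet, a count of this kind is implicit in \cite{MN}. We know of no earlier polynomial lower bound that holds for all metrics, even in dimension three.

Infinitely many hypersurfaces might still have bounded area. For $2\leq n\leq 6$ this was ruled out for bumpy metrics by Chodosh and Mantoulidis \cite{CM}, using Zhou's multiplicity one theorem \cite{Z}. Stevens and Sun \cite{StS} ruled it out unless $M$ contains a certain Cantor set of stable hypersurfaces, and left that case open. We remove the exception.

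\subsection{Theorem}\label{large}
{\em Every closed Riemannian manifold of dimension $3\leq n+1\leq 7$ contains connected, smooth, closed, embedded minimal hypersurfaces of arbitrarily large area.}

\subsection{Remark}
We do not prove Theorem \ref{large} for $n\geq 7$, and we obtain the exponent $n+1$ in Corollary \ref{count} only along a sequence. See Section \ref{open}.

\subsection{Overview of the proof}
We assume that $\M(\Lambda,p)$ is finite and run the Allen--Cahn gradient flow on a $p$-dimensional sweepout, in the framework of Gaspar and Guaraco \cite{GG}. Generically every trajectory ends at a critical point of index at most $p$, which is close to a disjoint union of minimal hypersurfaces with multiplicities. The connected unions have few possible areas, and each area accounts for one parameter of the sweepout. This is the Lusternik--Schnirelmann count of \cite{MN}. We carry it out with a conformal bump in a ball missed by all the hypersurfaces, a device taken from \cite{IMN}.

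The disconnected unions have too many possible areas for this count. In Section \ref{traps} we show that each of them leaves room for a {\em trap}, a minimal hypersurface $S$ enclosed by mean convex barriers. The idea of separating disjoint hypersurfaces by contracting ones is Song's \cite{So}. Our barriers are Gromov's $\mu$-bubbles \cite{Gr}, which need no tubular neighborhood.

The main new step is in Section \ref{flows}. A trajectory that has once avoided a shell around $S$ can afterwards approach $S$ only by whole sheets, and fewer than $\Lambda/|S|$ sheets can do so. It follows that at every later time one of $\lceil\Lambda/|S|\rceil$ fixed points lies off the interface. Thus $S$ accounts for at most that many parameters, however many critical levels are involved. Section \ref{proofmain} adds up these contributions.

Theorem \ref{large} is proved in Section \ref{unbounded}, independently of the Main Theorem.

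\section{Minimal hypersurfaces and traps}\label{traps}

\subsection{Basic facts}\label{facts}
Fix $K\geq 1$ with $\mathrm{Ric}\geq-K$. Varifolds are $n$-dimensional and integral, and $d_Z$ is the distance to a set $Z$. We freely use Allard's compactness theorem and the monotonicity formula. In particular, under bounds on mass and mean curvature, varifold convergence implies Hausdorff convergence of supports. We also use the following facts.

\begin{itemize}
\item[(A)] A connected minimal hypersurface $\Sigma$ has connected regular part. If the support of a stationary varifold misses the regular part of $\Sigma$, it misses $\Sigma$ \cite{I2}.

\item[(B)] If $g_k\to g$ smoothly and $\Sigma_k\in\M_{g_k}(\Lambda,p)$, a subsequence converges to a multiple of a member of $\M_g(\Lambda,p)$ \cite{SS,Sh,D2,Li}.

\item[(C)] The boundary of a local minimizer of $\Per-h\vol$ is a stable hypersurface of constant mean curvature outside a set of dimension at most $n-7$. A varifold limit of such boundaries, with bounded area and $h\to0$, has smooth embedded support outside a set of dimension at most $n-7$ \cite{SS} (see also \cite{BCW,BW}). On such a boundary, and on a minimal hypersurface, a point touched by a ball from one side is regular \cite{SS}.

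\item[(D)] Let $P$ be such a boundary or a minimal hypersurface, and let $x\notin P$. Let $H$ be the component towards $x$ of the mean curvature vector at a nearest point of $P$. For each $\delta>0$ there is a smooth $\tilde d\geq d_P$ near $x$ with $|\nabla\tilde d|=1$, $\tilde d(x)=d_P(x)$ and
$$\Delta\tilde d(x)\leq-H+Kd_P(x)+\delta.$$

\item[(E)] If $Z$ is the support of a stationary varifold, then $\Delta d_Z\leq Kd_Z$ on $M\setminus Z$ in the sense of distributions.
\end{itemize}

The last two are standard consequences of the Riccati equation. For (D), take the distance to a small piece of $P$ bent slightly away from $x$. For (E), take a smooth function touching $d_Z$ from below, slide its slightly bent level set along a minimizing geodesic until it touches $Z$, and apply the maximum principle \cite{Wh}. This gives the inequality in the viscosity sense, which suffices because $d_Z$ is locally semiconcave.

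A stationary varifold {\em does not cross} $\Sigma$ if, near each regular point of $\Sigma$, it is a sum of two stationary varifolds, one supported on each closed side. This holds for any limit of varifolds $V_k$ whose supports miss $\Sigma$ and which satisfy $\|\delta V_k\|(M)\to0$.

\subsection{Lemma}\label{cross}
{\em If $V$ does not cross the connected minimal hypersurface $\Sigma$, then $V=k\Sigma+V'$, where $k\geq0$ is an integer and $\spt V'\cap\Sigma=\emptyset$.}

\begin{proof}
By the strong maximum principle \cite{SW,Wh}, near each regular point $V$ is a multiple of $\Sigma$ plus a varifold disjoint from $\Sigma$. The multiple $k$ is constant by (A). Then $V-k\Sigma$ is stationary and misses the regular part of $\Sigma$, so it misses $\Sigma$ by (A).
\end{proof}

\subsection{Sides}
Let $\Sigma$ be a connected minimal hypersurface. Nearest points of $\Sigma$ are regular and the regular part is connected. Hence for small $r$ the set $\{0<d_\Sigma<r\}$ has one or two components, which we call the {\em sides} of $\Sigma$. For a side $\sigma$ we write $\sigma_r=\sigma\cap\{d_\Sigma<r\}$. We put $|\sigma|=|\Sigma|$ if there are two sides and $|\sigma|=2|\Sigma|$ if there is one.

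Integration along normal geodesics gives $\vol(\sigma_r)\leq(1+o(1))r|\sigma|$. By the coarea formula,
\begin{equation}\label{tube}
\liminf_{r\to0}\Per(\sigma_r;M\setminus\Sigma)\leq|\sigma|.
\end{equation}

A {\em barrier} in $\sigma$ is an open set $G$ with $\sigma_r\subset G\subset\sigma_\rho$ for some small $0<r<\rho$, which locally minimizes $\Per-h\vol$ in $M\setminus\Sigma$ for some $h>0$. The side is {\em contracting} if every $\sigma_\rho$ contains a barrier.

{\em From here to the end of the proof of the Main Theorem, we fix $p$ and $\Lambda>\omega_p(M)$ and assume that $\M=\M(\Lambda,p)$ is finite.} Otherwise there is nothing to prove.

\subsection{Lemma}\label{region}
{\em Let $Z$ be the union of a maximal family of pairwise disjoint members of $\M$, and let $\Omega$ be a component of $M\setminus Z$. Suppose that $\Omega$ contains a side $\sigma$ of a member of the family, with $|\sigma|\leq\Lambda$, which is not contracting. Then
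\begin{itemize}
\item[(i)] the other sides in $\Omega$ are contracting, and their total area is less than $|\sigma|$;
\item[(ii)] no nonzero stationary varifold is supported in $\Omega$.
\end{itemize}}

\begin{proof}
Let $Z'\subset\Omega$ be empty or the support of a stationary varifold. We may assume that $Z'\neq\emptyset$ or that $\Omega$ contains a second side. Put $d=d_{Z\cup Z'}$, and for small $r$ write $\Omega\cap\{d<r\}=\sigma_r\sqcup U_r$. Call $G$ admissible if $\sigma_r\subset G\subset\Omega\setminus U_r$ for some $r>0$. Perimeters are taken in $\Omega$. By \eqref{tube}, their infimum $\alpha$ over admissible sets is at most $|\sigma|$.

Choose a small $\rho$ and a smooth $\varphi:\Omega\to[-1,1]$, equal to $1$ on $\sigma_\rho$ and to $-1$ off $\sigma_{2\rho}$, with $\int_\Omega\varphi<0$. For $h>0$ let
$$J_h(G)=\Per(G)-h\int_G\varphi.$$
By (E) and the divergence theorem for $\nabla d$, an admissible $G$ satisfies, for almost every small $t$,
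\begin{align*}
\Per(G\cup\sigma_t)&\leq\Per(G)+Kt\vol(\sigma_t\setminus G),\\
\Per(G\setminus U_t)&\leq\Per(G)+Kt\vol(G\cap U_t).
\end{align*}
If $Kt<h$, neither operation increases $J_h$. So a minimizer $G_h$ among the sets with $\sigma_t\subset G\subset\Omega\setminus U_t$ minimizes $J_h$ among all admissible sets. Its boundary in $\Omega$ is a compact subset of $\Omega\setminus Z'$, and near this boundary $G_h$ is an unconstrained minimizer. Moreover $\Per(G_h)\to\alpha$ as $h\to0$, and $J_h(G_h)\leq|\sigma|$ by \eqref{tube}.

Along a sequence $h\to0$ the boundaries converge to a stationary varifold $V$ of mass $\alpha\leq\Lambda$. By Lemma \ref{cross}, each component of $\spt V$ belongs to the family or lies in $\Omega$. A component in $\Omega$ is smooth outside a set of dimension $n-7$. Indeed, away from $Z'$ the limit of $G_h$ minimizes perimeter, and near $Z'$ we apply (C). The second variation of $J_h$ at $G_h$ along any ambient vector field is nonnegative and differs from that of area by $O(h)$, so the component is stable. It would therefore belong to $\M$, against maximality. Hence $\spt V\subset Z$.

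It follows that $\partial G_h$ leaves every compact subset of $\Omega$. Since $\Omega$ is connected, along a subsequence either $G_h$ eventually misses each compact subset of $\Omega$, or it eventually contains each of them. In the first case the $G_h$ are arbitrarily thin barriers in $\sigma$, contrary to hypothesis.

So the second case holds. As $G_h$ misses $Z'$, we get $Z'=\emptyset$, which is (ii). In each other side $\sigma'$, the complement of $\overline{G_h}$ gives arbitrarily thin barriers, so $\sigma'$ is contracting. Short normal segments over any compact subset of the regular part of $\sigma'$ eventually all cross $\partial G_h$, so $\sum|\sigma'|\leq\alpha$. Finally, for small $h$,
$$\alpha\leq\Per(G_h)\leq|\sigma|+h\int_{G_h}\varphi<|\sigma|.\qedhere$$
\end{proof}

\subsection{Definition}
A hypersurface $S\in\M$ is a {\em trap} in either of the following cases.
\begin{itemize}
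\item[(a)] Every side of $S$ is contracting. We then put $\hat S=S$.
\item[(b)] Exactly one of two sides is contracting. The other lies in a component $\Omega$ of $M\setminus S$ that does not contain the first and supports no nonzero stationary varifold. We then put $\hat S=\Omega\cup S$.
\end{itemize}

\subsection{Proposition}\label{existtrap}
{\em Let $\Sigma_1,\dots,\Sigma_l\in\M$ be disjoint, with $l\geq2$, and suppose that their sides have area at most $\Lambda$. Then there is a trap $S$ such that each $\Sigma_i$ is equal to $S$ or disjoint from $\hat S$.}

\begin{proof}
Extend the $\Sigma_i$ to a maximal disjoint family with union $Z$. We may assume that no member is of type (a).

Some member has a contracting side. Otherwise, by Lemma \ref{region}(i), each component of $M\setminus Z$ adjacent to $\Sigma_1$ would contain just one side. The union of $\Sigma_1$ with these components would be open and closed, and would miss $\Sigma_2$.

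Among the members with a contracting side, let $S$ have least area. It has a second side $\sigma$, which is not contracting and lies in a component $\Omega$ of $M\setminus Z$. By Lemma \ref{region}(i), any other side in $\Omega$ would be contracting and of area less than $|S|$, which is impossible. By Lemma \ref{region}(ii), $S$ is of type (b).
\end{proof}

\subsection{Lemma}\label{quant}
{\em Let $S$ be a trap and $\theta>0$. Suppose that $\rho_0$ is small enough and $g'$ is close enough to $g$. Then every nonzero $g'$-stationary varifold of mass at most $\Lambda$ supported in $\{d_{\hat S}\leq\rho_0\}$ has mass within $\theta$ of $k|S|$ for some integer $k\geq1$.}

\begin{proof}
A limit of counterexamples is a nonzero $g$-stationary varifold supported in $\hat S$. It does not cross $S$. By Lemma \ref{cross} and the definition of a trap, it equals $kS$.
\end{proof}

\section{The Allen--Cahn equation}\label{ac}

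Let $W(u)=(1-u^2)^2/4$. For $u:M\to[-1,1]$ and $\e>0$, the energy measure, energy and interface are
$$\mu_u=\frac{3}{2\sqrt2}\left(\frac\e2|\nabla u|^2+\frac{W(u)}\e\right)d\!\vol,\quad E(u)=\mu_u(M),\quad I(u)=\{|u|\leq\tfrac34\}.$$
The energy decreases along the flow
\begin{equation}\label{flow}
\partial_tu=\Delta u-\e^{-2}W'(u),
\end{equation}
which preserves the bound $|u|\leq1$ and commutes with $u\mapsto-u$. We need three known theorems.

\subsection{Theorem \rm(\cite{HT,TW,Gua,Hi,Ga})}\label{elliptic}
{\em Let $v_k$ be critical points of $E$ with $\e_k\to0$, energy at most $\Lambda$ and index at most $p$. Along a subsequence, $\mu_{v_k}$ converges to the area measure of a possibly empty sum $\sum m_i\Sigma_i$, with disjoint $\Sigma_i\in\M(\Lambda,p)$ and positive integers $m_i$. The interfaces accumulate only on $\bigcup\Sigma_i$. If $\Sigma_i$ has only one side, then $m_i$ is even.}

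\subsection{Theorem \rm(\cite{I1,Son,T,PP})}\label{parabolic}
{\em Let $u_k$ solve \eqref{flow} on $M\times(a,b)$ with $\e_k\to0$, $|u_k|\leq1$ and energy at most $\Lambda$. Along a subsequence, the energy measures converge at every time to an integral Brakke flow. The interfaces accumulate only on its space-time support.}

\medskip
See \cite[Section 2.1]{CG} for the formulation on closed manifolds with general initial data. The last assertion is the clearing-out lemma of \cite{I1,PP}.

\subsection{Theorem \rm(\cite{GG,D1})}\label{width}
{\em Let $c_\e(p)$ be the infimum of $\max E$ over compact symmetric subsets of $H^1(M)\setminus\{0\}$ on whose quotient by $\pm1$ the class $w$ of the double cover has $w^p\neq0$. Then $c_\e(p)\to\omega_p(M)$ as $\e\to0$.}

\medskip
Fix $\Lambda_0\in(\omega_p(M),\Lambda)$, and let $Y$ be a Sobolev space $H^k(M)$ contained in $C^2(M)$. Take a nearly optimal set in Theorem \ref{width}. Truncate and mollify its elements, approximate it by a symmetric polyhedron, and pass to the $p$-skeleton. For small $\e$ this gives a finite complex $X$ of dimension $p$ with a free involution, and an odd continuous map
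\begin{equation}\label{sweepout}
f:X\to Y\quad\text{with}\quad|f(x)|<1,\quad E(f(x))<\Lambda_0,\quad w^p\neq0\text{ on }X/\pm.
\end{equation}
In particular, there is no odd continuous map $X\to\R^p\setminus\{0\}$.

The next lemma is the usual general position argument for index bounds (compare \cite{LS}).

\subsection{Lemma}\label{generic}
{\em Fix $\e$, and let $F$ be a finite composition of time maps of \eqref{flow}, possibly for different metrics. After an arbitrarily small odd perturbation of $f$, the trajectory starting at $F(f(x))$ converges to a critical point of index at most $p$ for every $x\in X$.}

\begin{proof}
Every trajectory converges, since $W$ is analytic \cite{Si}. By the center-stable manifold theorem (see \cite{CHT}), the trajectories that stay forever near a given critical point of index greater than $p$ lie in a $C^1$ submanifold of $Y$ of finite codimension greater than $p$. Countably many such neighborhoods cover all these critical points.

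The time maps are smooth. Their derivatives have dense range, by backward uniqueness for the adjoint equation. So they are transverse to every submanifold of finite codimension, and the initial data to be avoided lie in countably many $C^1$ submanifolds of codimension greater than $p$. Since $\dim X=p$ and the involution is free, a Baire-generic odd map misses them.
\end{proof}

\subsection{Lemma}\label{zeta}
{\em Let $B'$ be a small geodesic ball, and put $\zeta(u)=\int_{B'}(u-u^3/3)$. There is $\eta_0>0$ such that, for small $\e$, the conditions $|u|\leq 1$, $E(u)\leq\Lambda$ and $\zeta(u)=0$ imply $\mu_u(B')\geq\eta_0$.}

\begin{proof}
The gradient of $u-u^3/3$ is bounded by a constant times the energy density. So the Poincar\'e inequality gives $\int_{B'}|u-u^3/3|\leq C\mu_u(B')$. Since $\int W(u)\leq C\e\Lambda$, the left side is at least $\vol(B')/2$ for small $\e$.
\end{proof}

\section{Flows near a trap}\label{flows}

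\subsection{Choice of constants}\label{constants}
Let $0=\ell_0<\ell_1<\dots<\ell_J$ list zero and the numbers $k|\Sigma|\leq\Lambda$, where $k\in\mathbb N$ and $\Sigma\in\M$ is not a trap. Put $m_\Sigma=\lceil\Lambda/|\Sigma|\rceil$. Choose $\theta>0$ so that $\Lambda_0+5\theta<\Lambda$ and, for all $\Sigma\in\M$,
\begin{equation}\label{theta}
(m_\Sigma+8)\theta<|\Sigma|,\qquad\frac{\Lambda_0+5\theta}{|\Sigma|-8\theta}<\frac{\Lambda}{|\Sigma|}.
\end{equation}

Choose a small closed ball $B$ disjoint from all members of $\M$, and a smaller concentric ball $B'$. Let $\xi:M\to[0,1]$ be smooth, supported in $B$ and equal to $1$ on $B'$. Put $g'=e^{2\kappa\xi}g$ with $\kappa>0$. The energy $E'$ of $g'$ satisfies
\begin{equation}\label{compare}
E(u)+\kappa\mu_u(B')\leq E'(u)\leq e^{(n+1)\kappa}E(u).
\end{equation}
Fix $\kappa$ and $\rho_0$ so small that the following conditions hold.
\begin{itemize}
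\item Every member of $\M_{g'}(\Lambda,p)$ misses $B$, and so belongs to $\M$. This is possible by (B).
\item Lemma \ref{quant} holds for every trap and for both metrics.
\item For every trap $S$, the set $\{0<d_{\hat S}\leq\rho_0\}$ misses $B$ and misses all members of $\M$ disjoint from $\hat S$.
\item $e^{(n+1)\kappa}\ell_j<\ell_{j+1}$ for $j<J$, and $(2J+1)(e^{(n+1)\kappa}-1)\Lambda\leq\theta$.
\end{itemize}

A {\em path} is a continuous function $u:M\times[0,\infty)\to[-1,1]$, of initial energy less than $\Lambda_0$, which solves \eqref{flow} for $g$ or for $g'$ and switches metric at most $2J+1$ times. Write $\mu_t$ and $I_t$ for its energy measure, in the current metric, and its interface. The jumps of the energy at the switches add up to at most $\theta$. If $\D[t,t']$ is the energy dissipated by the flow during $[t,t']$, then
\begin{equation}\label{budget}
\mu_t(M)+\D[0,t]\leq\Lambda_0+\theta.
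\end{equation}

An integer $s\geq2$ is {\em $\delta$-quiet} if there is no switch in $[s-2,s+2]$ and $\D[s-2,s+2]<\delta$. By \eqref{budget}, the number of integers that are not $\delta$-quiet is at most an integer $R(\delta)$ independent of $\e$ and of the path.

A set is {\em clear} at time $t$ if it misses $I_t$. Where $|u|>3/4$, the function $1-|u|$ is a subsolution of $\partial_t-\Delta+c\e^{-2}$. So $1-|u|$ and the energy density are exponentially small in $1/\e$ at a fixed distance inside a clear region of space-time on which $g'=g$.

\subsection{Shells}
For the rest of this section fix a trap $S$, and put $d=d_{\hat S}$ and $m=m_S$. A {\em collar} $G$ is the union of $\hat S$ with one barrier in each side of $S$ outside $\hat S$. There are collars in every neighborhood of $\hat S$. The mean curvature vector of $\partial G$ points into $G$ and has length at least some $h>0$.

Put $\phi=\dist(\cdot,M\setminus G)$. Fix $s_0>0$ so small that $\phi>2s_0$ on $\hat S$, that $4Ks_0<h$, and that the $2s_0$-neighborhoods of the finitely many components of $\partial G$ are disjoint. Define the neighborhood $N=\{\phi>s_0\}$ of $\hat S$, and the {\em shells}
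$$\A(a)=\{d\leq a\}\setminus N.$$

The first lemma says that a clear shell cannot be entered from inside, and can be eroded only at an exponential rate from outside. The subsolution is of the type introduced in \cite{ESS}.

\subsection{Lemma}\label{shell}
{\em Put $\gamma=\frac14e^{-2(K+1)}$. Suppose that $a\leq\rho_0$, that $\overline G\subset\{d<\gamma a\}$, and that $\e$ is small in terms of $G$ and $a$. If $\A(a)$ is clear during $[s-1,s]$, then $\A(\gamma a)$ is clear during $[s-1,s+1]$.}

\begin{proof}
On $O=\{d<a,\ \phi<2s_0\}$ the two metrics agree. The sign of $u$ on $\A(a)\times[s-1,s]$ extends to a locally constant function on $O$: near each component of $\partial G$, use the sign on that component. Multiplying $u$ by this function, we may assume that $u>3/4$ on the shell.

Measure time $t\in[0,3/2]$ from $s-1/2$. For small $\delta>0$ set
$$\psi=\min\left\{\tfrac a2e^{-(K+1)t}-d,\ \ s_0-2\delta+6\delta t-\phi\right\}.$$
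Then $\psi\leq-\delta$ on $\partial O$, and $\psi\geq\delta$ on $\A(\gamma a)$ for $t\geq1/2$. At $t=0$ we have $u\geq1-\e^2$ wherever $\psi>-\delta$.

At a point where $|\psi|<\delta$, the minimum is attained by only one of the two terms. By (D), and if $\delta$ is small enough, $\psi$ is touched from below there by a smooth $\tilde\psi$ with
$$|\nabla\tilde\psi|=1,\qquad(\partial_t-\Delta)\tilde\psi\leq-\delta.$$
Indeed, the two terms give the bounds $-\frac a2e^{-(K+1)t}+(K+1)\delta$ and $7\delta-h+2Ks_0$.

Let $q(r)=\tanh(r/\sqrt2)$, so that $q''=W'(q)$. Choose $\beta>0$ with $\delta q'+\beta W''(q)\geq\beta$ on $\R$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta(r)=r$ for $|r|\leq\delta/2$, and locally constant for $|r|\geq3\delta/4$. Put
$$v=q(\vartheta(\psi)/\e)-\beta\e.$$
Then $v<-1$ where $\psi\leq-\delta$, and $v<1-\e^2$ everywhere. So $v<u$ at $t=0$ and on $\partial O$.

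At a first point of contact between $v$ and $u$, replace $\psi$ by $\tilde\psi$. (If $\psi\geq\delta$ there, $v$ is locally constant and no replacement is needed.) The quantity $\e^2(\partial_t-\Delta)v+W'(v)$ must be nonnegative at that point. It equals
$$\e q'\vartheta'(\partial_t-\Delta)\tilde\psi-\e q'\vartheta''+(1-\vartheta'^2)W'(q)-\beta\e W''(q)+O(\e^2).$$
If $|\psi|\leq\delta/2$, this is at most $-\beta\e+O(\e^2)$. Otherwise the first term is nonpositive, the next two are exponentially small, and $W''(q)>1$. In both cases it is negative. Hence $v<u$ throughout, and $u>3/4$ where $\psi\geq\delta$.
\end{proof}

Let $\mathcal V$ be the set of varifolds of mass at most $\Lambda_0+\theta$, stationary for $g$ or $g'$, of the form $kS+V'$ with $\spt V'\cap\hat S=\emptyset$. It is compact by Lemma \ref{cross}.

\subsection{Lemma}\label{harnack}
{\em For every $c>0$ there is $a>0$ with the following property. If $V\in\mathcal V$, every component of $\spt V$ that meets $\{d\leq2a\}$ lies in $\{d<c\}$.}

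\begin{proof}
Each component carries a member of $\mathcal V$. A limit of counterexamples would be a member of $\mathcal V$ whose support is connected, meets $S$, and is not contained in $S$. This is impossible.
\end{proof}

If $\overline G\subset\{d<b\}$, a {\em cutoff} for $\A(b)$ is a smooth $\chi:M\to[0,1]$, equal to $1$ on $G$ and supported in $\{d<b\}$. Distances between measures are bounded Lipschitz distances.

\subsection{Lemma}\label{quiet}
{\em For every $\eta>0$ there is $\delta>0$ with the following property. Let $\A(b)$ be a shell with $\overline G\subset\{d<b\}$, $b\leq\rho_0$, and cutoff $\chi$. Let $\e$ be small in terms of these data. Suppose that $s$ is $\delta$-quiet and that $\A(b)$ is clear during $[s-2,s+2]$. Then there are $V\in\mathcal V$ and a stationary varifold $V^{\rm in}$ of mass at most $\Lambda$, supported in $\{d\leq\rho_0\}$, such that
\begin{itemize}
\item[(i)] $\chi\mu_s$ and $(1-\chi)\mu_s$ are within $\eta$ of $\|V^{\rm in}\|$ and $\|V\|$, respectively;
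\item[(ii)] $I_t\setminus N$ lies in the $\eta$-neighborhood of $\spt V$ for $|t-s|\leq1$.
\end{itemize}}

\medskip
It is important that $\delta$ does not depend on the shell.

\begin{proof}
Otherwise, for each $\delta$ in a sequence tending to zero, there are a shell and counterexamples with $\e\to0$. Translate $s$ to $0$. By Theorem \ref{parabolic} the counterexamples subconverge to a Brakke flow on $(-2,2)$, which has no mass inside the shell. It is therefore the sum of an inner Brakke flow, supported in $G$, and an outer one, supported in $\{d\geq b\}$. Each loses mass at most $\delta$, and so has $\iint|H|^2\leq\delta$.

Now let $\delta\to0$. For each of the two flows choose a time slice with $\int|H|^2\leq\delta$. These slices subconverge to stationary varifolds $V^{\rm in}$ and $V$. The outer slices miss $\hat S$, so $V\in\mathcal V$ by Lemma \ref{cross}.

Apply Brakke's inequality to a test function with values in $[0,1]$ and to one minus that function. This shows that the integral of the test function varies by $O(\delta^{1/2})$ in time. So all slices converge to the same limits. By the monotonicity formula for Brakke flows, the supports of the outer flows over $[-1,1]$ accumulate only on $\spt V$. Hence the limit flows satisfy (i) and (ii) with $\eta/2$ once $\delta$ is small. By Theorem \ref{parabolic}, the counterexamples then satisfy them with $\eta$ for small $\e$, a contradiction.
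\end{proof}

\subsection{A sequence of shells}\label{sequence}
Let $\delta_0$ be given by Lemma \ref{quiet} for $\eta=\theta$, and put $a_1=\rho_0/2$. For $i=1,\dots,2m$ we make the following choices, in order.
\begin{itemize}
\item Take $\eta_i<\min\{a_i,\theta\}$ so small that $\eta_i(1+\|\chi_j\|_{C^1})\leq\theta$ for all $j<i$. Let $\delta_i\leq\delta_0$ be given by Lemma \ref{quiet} for $\eta_i$.
\item Put $b_i=\gamma^{R(\delta_i)+5}a_i$. Take a collar $G_i$ with closure in $\{d<b_i\}$. Denote by $N_i$ and $\A_i(\cdot)$ its neighborhood and shells, and let $\chi_i$ be a cutoff for $\A_i(b_i)$.
\item Take $c_i>0$ with $\{d\leq2c_i\}\subset N_i$. Let $a_{i+1}<c_i/2$ be given by Lemma \ref{harnack} for $c_i$.
\end{itemize}

A path is {\em in state $i$ at time $s\geq 1$} if $\A_i(a_i)$ is clear during $[s-1,s]$. It is {\em caught by $S$} at time $s$ if it is in state $2m$. Choose points $x_i^S\in\partial G_i$ for $m<i\leq2m$.

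\subsection{Proposition}\label{caught}
{\em For all sufficiently small $\e$, the following holds. If a path is caught by $S$ at time $s$, then at every time $t\geq s$ at least one of the $m$ numbers $u(x_i^S,t)$ is nonzero.}

\begin{proof}
{\em Passing from one state to the next.} Suppose that the path is in a state $i>m$ at time $s$. By iterating Lemma \ref{shell}, $\A_i(b_i)$ is clear during $[s-1,s+R(\delta_i)+5]$. There is a $\delta_i$-quiet time $s'\in[s+1,s+R(\delta_i)+2]$. In particular $u(x_i^S,t)\neq0$ for $t\in[s,s']$. Let $V$ be given by Lemma \ref{quiet} at $s'$.

If $\spt V$ misses $\{d\leq2a_i\}$, put $j=i$. Otherwise, by Lemma \ref{harnack}, some component of $\spt V$ lies in $\{d<c_{i-1}\}$. If $\spt V$ meets $\{c_{i-1}\leq d\leq2a_{i-1}\}$, then a different component lies in $\{d<c_{i-2}\}$, and we continue in this way. Each component found has mass at least $|S|-\theta$ by Lemma \ref{quant}. By \eqref{theta} we find fewer than $m$ of them. So we stop at some $j\geq1$ such that $\spt V$ misses $\{c_j\leq d\leq2a_j\}$ and has at least $i-j$ components in $\{d<c_j\}$. By Lemma \ref{quant} and \eqref{theta},
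\begin{equation}\label{absorb}
\big|\,\|V\|(\{d<c_j\})-k'|S|\,\big|\leq\theta\quad\text{for some integer }k'\geq i-j.
\end{equation}

In either case, Lemma \ref{quiet}(ii) shows that the path is in state $j$ at time $s'$. Here we use that $N_i$ misses $\A_j(a_j)$ for $j\leq i$.

We repeat this step, starting from state $2m$. It remains to show that the state never drops by $m$ or more in total.

{\em Counting sheets.} Very long time intervals may allow energy to leak across a clear shell. We therefore use the fact that the energy inside the shell is quantized.

In state $i$ let $e(t)=\int\chi_i\,d\mu_t$. At each $\delta_0$-quiet time $t\in(s,s']$, Lemmas \ref{quiet} and \ref{quant} show that $e(t)$ is within $2\theta$ of $k(t)|S|$ for an integer $k(t)\geq0$. Suppose that the state changes from $i$ to $j<i$ at $s'$. By \eqref{absorb} and the choice of $\eta_i$, the new value of $e(s')$ is within $4\theta$ of $(k(s')+k')|S|$. We then replace $k(s')$ by $k(s')+k'$.

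Let $t<t'$ be consecutive $\delta_0$-quiet times at which $k$ is defined, so that the path keeps its state between them. Then $t'-t\leq R(\delta_0)+1$. Between switches,
$$\frac{de}{dt}=-\frac{3}{2\sqrt2}\int\e\left(\chi_i\,u_t^2+u_t\langle\nabla\chi_i,\nabla u\rangle\right).$$
The gradient of $\chi_i$ is supported inside the clear shell. By the Cauchy--Schwarz inequality and \eqref{budget}, the last term contributes less than $\theta$ over $[t,t']$ when $\e$ is small. The switches contribute at most $\theta$. Therefore
$$(k(t)-k(t'))|S|\leq\D[t,t']+8\theta.$$
Since $k$ is an integer, this implies $(k(t)-k(t'))(|S|-8\theta)\leq\D[t,t']$.

So the nonnegative quantity
$$k(t)(|S|-8\theta)+\D[0,t]$$
is nondecreasing along the $\delta_0$-quiet times. It increases by at least $(i-j)(|S|-8\theta)$ when the state changes from $i$ to $j$. By \eqref{budget} it never exceeds $\Lambda_0+5\theta$. By \eqref{theta}, the total drop of the state is less than $\Lambda/|S|\leq m$.
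\end{proof}

\section{Proof of Main Theorem}\label{proofmain}

We keep the constants of Section \ref{constants} and construct the shells of Section \ref{sequence} for every trap. Let $\zeta$ and $\eta_0$ be as in Lemma \ref{zeta}. Choose $\tau>0$ with
\begin{equation}\label{tau}
3\tau<\kappa\eta_0,\qquad e^{(n+1)\kappa}(\ell_j+2\tau)<\ell_{j+1}-\tau\quad\text{for }j<J.
\end{equation}

\subsection{Claim}\label{dichotomy}
{\em Let $\e$ be small, and let $v$ be a critical point of $E$ or $E'$ with energy at most $\Lambda$ and index at most $p$. Then either every path converging to $v$ is caught by some trap, or the energy of $v$ is within $\tau$ of some $\ell_j$.}

\begin{proof}
Apply Theorem \ref{elliptic} to a sequence of counterexamples with $\e\to0$. For either metric the limit is a sum $\sum m_i\Sigma_i$ with $\Sigma_i\in\M$. All sides of the $\Sigma_i$ have area at most $\Lambda$, since $m_i$ is even when $\Sigma_i$ has one side.

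If the sum is empty, or is a multiple of a single hypersurface that is not a trap, its mass is some $\ell_j$. Otherwise, by Proposition \ref{existtrap}, there is a trap $S$ such that each $\Sigma_i$ equals $S$ or misses $\hat S$. By the choice of $\rho_0$, the limit misses the compact shell $\A_{2m_S}(a_{2m_S})$ of this trap. Hence so does the interface of $v$ for small $\e$, and a path converging to $v$ is caught.
\end{proof}

Fix $\e$ so small that \eqref{sweepout}, Lemma \ref{zeta}, Proposition \ref{caught} and Claim \ref{dichotomy} all apply. We construct times
$$0<T_J<T_J'<T_{J-1}<\dots<T_0<T_0'$$
and paths $u_x$ with $u_x(0)=f(x)$. The paths use $g'$ on the intervals $[T_j,T_j']$ and after $T_0'$, and use $g$ otherwise. They depend continuously and oddly on $x\in X$. Put
$$X_j=\{x\in X:\zeta(u_x(T_j'))\neq0\}.$$
We arrange, by downward induction on $j$, the following two conditions.
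\begin{itemize}
\item[$(P_j)$] For each $x\notin X_{j+1}\cup\dots\cup X_J$, either $u_x$ has been caught by time $T_j$, or $E(u_x(T_j))<\ell_j+2\tau$.
\item[$(P_j')$] The same holds with $T_j'$ and $E'$ in place of $T_j$ and $E$.
\end{itemize}
All these alternatives are open in $x$ and $f$, and $X$ is compact. So conditions already arranged survive small perturbations of $f$. At the start of each stage we perturb $f$ as in Lemma \ref{generic}, so that Claim \ref{dichotomy} applies to the limit of every trajectory of that stage. Once every $x$ satisfies one of the alternatives at some time, compactness and the monotonicity of the energy give a common time.

Running the flow of $g$ from $f$ gives $(P_J)$.

Assume $(P_j)$ and switch to $g'$. Suppose that $E(u_x(T_j))<\ell_j+2\tau$ and $j<J$. By \eqref{compare} and \eqref{tau}, the new energy is less than $\ell_{j+1}-\tau$. So the trajectory is caught, or its limiting energy is at most $\ell_j+\tau$. The same conclusion is immediate when $j=J$. This gives $(P_j')$.

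Assume $(P_j')$, and let $x\notin X_j\cup\dots\cup X_J$ be a point whose path has not been caught by time $T_j'$. By Lemma \ref{zeta}, \eqref{compare} and \eqref{tau},
\begin{equation}\label{drop}
E(u_x(T_j'))<\ell_j+2\tau-\kappa\eta_0<\ell_j-\tau.
\end{equation}
If $j\geq1$, switch back to $g$. The trajectory is caught, or its limiting energy is at most $\ell_{j-1}+\tau$. This gives $(P_{j-1})$.

For $j=0$, inequality \eqref{drop} is impossible. So every $x$ lies in some $X_j$ or has been caught by time $T_0'$. By Proposition \ref{caught}, the odd continuous map
$$x\mapsto\Big(\big(\zeta(u_x(T_j'))\big)_{0\leq j\leq J},\ \big(u_x(x_i^S,T_0')\big)_{S,i}\Big)$$
has no zero. Its target has dimension $J+1+\sum_Sm_S$, where $S$ runs over the traps. By \eqref{sweepout} this dimension is at least $p+1$. Hence
$$p\leq J+\sum_{S\text{ a trap}}m_S\leq\sum_{\Sigma\in\M}\left\lceil\frac\Lambda{|\Sigma|}\right\rceil.$$
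This proves the Main Theorem. \qed

\begin{proof}[Proof of Corollaries \ref{yau} and \ref{count}]
By the Weyl law \cite{LMN}, the largest $p$ with $\omega_p(M)<\Lambda$ is asymptotic to $a(n)^{-n-1}\vol(M)^{-n}\Lambda^{n+1}$, where $a(n)>0$ is a dimensional constant. The areas of minimal hypersurfaces have a positive lower bound. So the sum in the Main Theorem is at most $C\Lambda N(\Lambda)$ for large $\Lambda$. This gives $N(\Lambda)\geq c\Lambda^n$ and Corollary \ref{yau}.

The sum is also at most $N(\Lambda)+\sum_{k\geq1}N(\Lambda/k)$. Suppose that $L=\limsup N(\Lambda)/\Lambda^{n+1}$ is finite. Then $N(t)\leq Ct^{n+1}$ for all $t>0$, and Fatou's lemma gives
$$a(n)^{-n-1}\vol(M)^{-n}\leq L\Big(1+\sum_{k\geq1}k^{-n-1}\Big)\leq3L.\qedhere$$
\end{proof}

\section{Unbounded area}\label{unbounded}

We now prove Theorem \ref{large}. Let $2\leq n\leq6$, and suppose that all connected minimal hypersurfaces have area at most $A_0$. In this section we use the terminology of \cite{So,StS}: a side is {\em contracting} if it is foliated by hypersurfaces whose mean curvature vectors are nonzero and point towards the minimal hypersurface.

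\subsection{Known results}
We use two results of Stevens and Sun. First, $M$ contains no {\em weak core} \cite[Sections 4 and 6]{StS}. This is a compact domain with nonempty contracting minimal boundary whose interior contains no minimal hypersurface with a contracting side.

Second, $M$ contains a non-monotonic accumulating minimal hypersurface $\Sigma$ \cite[Theorem 1.4]{StS}. We spell out what this provides. If $\Sigma$ is one-sided, we pass to the double cover of a tubular neighborhood; we only use the part $t>0$ below, which embeds in $M$.

The hypersurface $\Sigma$ is stable and degenerate. The implicit function theorem foliates a neighborhood by graphs $\Sigma_t$, $|t|\leq\tau_0$, whose mean curvatures $H_t$ are multiples of the positive Jacobi field. Every minimal graph sufficiently close to $\Sigma$ is a leaf (see \cite[Lemma 11]{So}). The function $F(t)=|\Sigma_t|$ is smooth, $H_t$ has the sign of $F'(t)$, and $|H_t|\leq C|F'(t)|$. After possibly reversing $t$, non-monotonicity says that $F'$ takes both signs on every interval $(0,\tau)$.

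Using orthogonal trajectories, we write $g=\phi^2dt^2+g_t$ on $\Sigma\times[-\tau_0,\tau_0]$. From now on $\tau>0$ is a small zero of $F'$, and all constants are independent of $\tau$.

We also use Song's widths \cite[Theorems 9 and 10]{So}. Let $U$ be a compact connected domain with contracting minimal boundary, and let $A$ be the largest area of a boundary component. Attach a product cylinder to each boundary component. Let $\tilde\omega_p$ be the limit of the relative $p$-widths of a compact exhaustion of the resulting manifold. Then
\begin{equation}\label{song}
pA\leq\tilde\omega_p=\sum_jm_j|\Gamma_j|
\end{equation}
for some positive integers $m_j$ and connected minimal hypersurfaces $\Gamma_j$ in the interior of $U$.

\subsection{Lemma}\label{leaves}
{\em If $\tau$ is small, every connected minimal hypersurface in $\Sigma\times(0,\tau)$ is a leaf.}

\begin{proof}
A stable one is a leaf, by the area bound and the curvature estimates of \cite{SS}. The same holds for a one-sided one with stable double cover.

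It follows that $F'$ vanishes to infinite order at each local maximum $t_0\in(0,\tau)$ of $F$. Otherwise $t_0$ is an isolated zero of $F'$. Let $a<t_0<b$ be the adjacent zeros. A hypersurface with a contracting side is stable, and $\Sigma_{t_0}$ has no contracting side. So $\Sigma\times[a,b]$ would be a weak core.

Now let $\Gamma$ be connected and minimal, but not a leaf. Let $[t_1,t_2]$ be the range of $t$ on $\Gamma$, and put $D=t_2-t_1$. The maximum principle gives $F'(t_1)>0>F'(t_2)$. So $F$ has a local maximum in between, and Taylor's theorem gives $|H_t|\leq CD^{2n+3}$ on $[t_1,t_2]$.

Let $\nu^T$ be the part of the unit normal of $\Gamma$ tangent to the leaves. The form of the metric gives $\operatorname{div}_\Gamma\partial_t=\phi H_t+O(|\nu^T|^2)$. Hence
$$0=\int_\Gamma\operatorname{div}_\Gamma\big((t-t_1)\partial_t\big)=\int_\Gamma(1+O(D))|\nu^T|^2+(t-t_1)\phi H_t.$$
Since $|\Gamma|\leq A_0$, we get $\int_\Gamma|\nabla^\Gamma t|\leq CD^{n+2}$.

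Fix an integer $L$, and divide $[t_1,t_2]$ into $L$ equal intervals. By the coarea formula, in the first and last third of each interval there is a regular level whose slice of $\Gamma$ has measure at most $CLD^{n+1}$. By monotonicity, the piece $\Gamma'$ between these two levels has area at least $c(D/L)^n$. So $|\partial\Gamma'|\leq|\Gamma'|$ when $\tau$ is small in terms of $L$. The Michael--Simon inequality \cite{MS},
$$|\Gamma'|^{(n-1)/n}\leq C(|\partial\Gamma'|+|\Gamma'|),$$
then gives $|\Gamma'|\geq c_0$ with $c_0$ independent of $L$. This is a contradiction if $Lc_0>A_0$.
\end{proof}

The next lemma rests on Yomdin's quantitative form of Sard's theorem \cite{Yo}, whose one-dimensional case is elementary.

\subsection{Lemma}\label{gap}
{\em There are $0<a<b\leq\tau$ such that $U=\Sigma\times[a,b]$ has contracting minimal boundary and the following holds. Put $A=\max\{F(a),F(b)\}$. There are $0<\eta\leq\delta$, with $\eta\geq c\delta^{4/3}$ and $\delta\to0$ as $\tau\to0$, such that $F\leq A+\delta$ on $[a,b]$ and every critical value of $F$ on $(a,b)$ is at least $A+\eta$.}

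\begin{proof}
Divide $[0,\tau_0]$ into intervals of length about $s^{1/4}$. On an interval with at least three zeros of $F'$, the oscillation of $F$ is at most $Cs$. So the critical values of $F$ are covered by $Cs^{-1/4}$ intervals of length $s$. Taking $s$ to be a small multiple of $\delta_1^{4/3}$, we see that every interval of small length $\delta_1$ contains an open interval of length $c\delta_1^{4/3}$ free of critical values.

Choose $0<t_1<t_2<\tau$ with $F'(t_1)>0>F'(t_2)$. Put $y_1=\max\{F(t_1),F(t_2)\}$, and let $y_1+\delta_1$ be the maximum of $F$ on $[t_1,t_2]$. Let $(y,y+\eta_1)\subset(y_1,y_1+\delta_1)$ be free of critical values, with $\eta_1=c\delta_1^{4/3}$. Take a component of $\{F>y+\eta_1/2\}$ in $(t_1,t_2)$, and extend it on both sides to the nearest zeros $a$ and $b$ of $F'$.

The boundary of $U$ is minimal and contracting, and $A\leq y$. Put $\eta=y+\eta_1-A$ and $\delta=y_1+\delta_1-A$. Then $\eta\geq\eta_1$, and so $\delta\leq\eta+\delta_1\leq C\eta^{3/4}$. The other assertions are immediate.
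\end{proof}

For this thin domain we improve Song's upper bound $\tilde\omega_p\leq pA+Cp^{1/(n+1)}$. The construction is a simple variant of Guth's bend-and-cancel argument \cite{Gu}.

\subsection{Proposition}\label{excess}
{\em If $\tau$ is small and $p\delta\leq A/2$, then $\tilde\omega_p\leq pA+C\delta^{1/2}$.}

\begin{proof}
Identify $U$ together with its cylinders with $\Sigma\times\R$. Slices over $[a,b]$ have area at most $A+\delta$, and all other slices have area at most $A$.

Put $T=[a-1,b+1]$, and let $\lambda_1,\lambda_2$ be affine maps of $T$ onto its two halves. For $r\leq r_0$ let $D_1(r),D_2(r)\subset\Sigma$ be disjoint geodesic balls of radius $r$ with fixed centers. For small $r_0$ and $\tau$, their areas in every slice are within ten percent of the area of a Euclidean ball of radius $r$.

Choose a continuous $\chi:\mathbb C\to[0,1]$ of compact support, equal to $1$ on $[a,b]$ and zero on $\R\setminus T$. For a nonzero real polynomial $Q$ of degree at most $p$, let $\hat k(Q)$ be the sum of $\chi$ over the complex roots of $Q$, counted with multiplicity. This is a continuous even function of $Q$. Put
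$$k_0=\delta^{-1/2},\qquad r=r_0\min\{1,(\hat k-k_0)_+\}.$$

Define $\tilde Q(x,t)=Q(\lambda_i(t))$ on the tubes $D_i(r)\times T$, and $\tilde Q(x,t)=Q(t)$ elsewhere. On each $\Sigma\times[-R,R]$, the set $\{\tilde Q<0\}$ varies continuously in volume. Up to a null set, it is replaced by its complement when $Q$ is replaced by $-Q$. So the relative boundaries form a $p$-sweepout parametrized by $\mathbb{RP}^p$. They consist of boundedly many pieces of slices and of tube boundaries, so there is no concentration of mass.

Let $l$, $k$ and $k'$ count the roots of $Q$ in $\R$, $T$ and $[a,b]$, with multiplicity. The slice through a root in $T$ loses two disks, and the root contributes only one disk inside the tubes. The boundaries of the tubes have area at most $Cr^{n-1}$. So the mass is at most
$$lA+k'\delta+Cr^{n-1}-ckr^n.$$

Fix $r_0$ with $Cr_0^{n-1}\leq A/2$. If $l<p$, the mass is at most $pA$. If $l=p$, all roots are real and $k'\leq\hat k\leq k$. There are three cases.
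\begin{itemize}
\item If $\hat k\leq k_0$, then $r=0$, and the excess over $pA$ is at most $k_0\delta=\delta^{1/2}$.
\item If $k_0\leq\hat k\leq k_0+1$, the excess is at most
$$(k_0+1)\delta+\max_{r\geq0}\,(Cr^{n-1}-ck_0r^n)\leq2\delta^{1/2}+C'k_0^{1-n}\leq C''\delta^{1/2}.$$
\item If $\hat k\geq k_0+1$, then $r=r_0$. The excess is at most $Cr_0^{n-1}-k(cr_0^n-\delta)$, which is negative for small $\delta$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Take $p=\lfloor A/(2\delta)\rfloor$, and put $m=\sum m_j$ in \eqref{song}. By Lemmas \ref{leaves} and \ref{gap}, every $\Gamma_j$ has area in $[A+\eta,A+\delta]$. So $m(A+\delta)\geq pA$. Since $p\delta\leq A/2$ and $m$ is an integer, this forces $m\geq p$. By Proposition \ref{excess},
$$p(A+\eta)\leq\tilde\omega_p\leq pA+C\delta^{1/2}.$$
Hence $\eta\leq C\delta^{3/2}$. For small $\tau$ this contradicts $\eta\geq c\delta^{4/3}$.
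\end{proof}

\section{Open problems}\label{open}

We expect Theorem \ref{large} to hold for $n\geq7$ as well. Our proof uses the fact that stable hypersurfaces close to a smooth stable one are leaves of a single foliation. We do not know a substitute for this near a singular one.

It would be natural to have $N(\Lambda)\geq c\Lambda^{n+1}$ for all large $\Lambda$. The Main Theorem does not exclude that, for some values of $\Lambda$, most of the sum comes from high multiples of hypersurfaces of much smaller area.

Finally, one can ask whether the ceiling in the Main Theorem can be replaced by the integer part. The inequality would then say that there are at least $p$ pairs $(k,\Sigma)$, with $\Sigma$ connected and $k\geq1$, such that $k|\Sigma|\leq\Lambda$. Our argument misses this by at most one for each trap.

\begin{thebibliography}{99}

\bibitem{BCW} C. Bellettini, O. Chodosh and N. Wickramasekera, {\em Curvature estimates and sheeting theorems for weakly stable CMC hypersurfaces}, Adv. Math. 352 (2019).

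\bibitem{BW} C. Bellettini and N. Wickramasekera, {\em Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness}, arXiv:1902.09669.

\bibitem{CG} J. Chen and P. Gaspar, {\em Mean curvature flow and low energy solutions of the parabolic Allen--Cahn equation on the three-sphere}, arXiv:2107.09140.

\bibitem{CHT} X.-Y. Chen, J. Hale and B. Tan, {\em Invariant foliations for $C^1$ semigroups in Banach spaces}, J. Differential Equations 139 (1997).

\bibitem{CM} O. Chodosh and C. Mantoulidis, {\em Minimal hypersurfaces with arbitrarily large area}, Int. Math. Res. Not. (2021).

\bibitem{D1} A. Dey, {\em A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).

\bibitem{D2} A. Dey, {\em Compactness of certain class of singular minimal hypersurfaces}, arXiv:1901.05840.

\bibitem{ESS} L. C. Evans, H. M. Soner and P. Souganidis, {\em Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. 45 (1992).

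\bibitem{Ga} P. Gaspar, {\em The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. 30 (2020).

\bibitem{GG} P. Gaspar and M. Guaraco, {\em The Allen--Cahn equation on closed manifolds}, Calc. Var. 57 (2018).

\bibitem{Gr} M. Gromov, {\em Plateau--Stein manifolds}, Cent. Eur. J. Math. 12 (2014).

\bibitem{Gua} M. Guaraco, {\em Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem{Gu} L. Guth, {\em Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{Hi} F. Hiesmayr, {\em Spectrum and index of two-sided Allen--Cahn minimal hypersurfaces}, Comm. Partial Differential Equations 43 (2018).

\bibitem{HT} J. Hutchinson and Y. Tonegawa, {\em Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. 10 (2000).

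\bibitem{I1} T. Ilmanen, {\em Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993).

\bibitem{I2} T. Ilmanen, {\em A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. 4 (1996).

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, {\em Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).

\bibitem{LS} A. Lazer and S. Solimini, {\em Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. 12 (1988).

\bibitem{Li} Y. Li, {\em Existence of infinitely many minimal hypersurfaces in higher-dimensional closed manifolds with generic metrics}, J. Differential Geom. 124 (2023).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, {\em Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem{MN} F. C. Marques and A. Neves, {\em Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

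\bibitem{MS} J. Michael and L. Simon, {\em Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{PP} A. Pisante and F. Punzo, {\em Allen--Cahn approximation of mean curvature flow in Riemannian manifolds I, II}, arXiv:1308.0569 and arXiv:1308.0570.

\bibitem{Pi} J. Pitts, {\em Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{SS} R. Schoen and L. Simon, {\em Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Sh} B. Sharp, {\em Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

\bibitem{Si} L. Simon, {\em Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{SW} B. Solomon and B. White, {\em A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

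\bibitem{Son} H. M. Soner, {\em Ginzburg--Landau equation and motion by mean curvature I, II}, J. Geom. Anal. 7 (1997).

\bibitem{So} A. Song, {\em Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).

\bibitem{StS} J. Stevens and A. Sun, {\em Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions}, arXiv:2112.02389.

\bibitem{T} Y. Tonegawa, {\em Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003).

\bibitem{TW} Y. Tonegawa and N. Wickramasekera, {\em Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).

\bibitem{Wh} B. White, {\em The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{Y} S.-T. Yau, {\em Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.

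\bibitem{Yo} Y. Yomdin, {\em The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

\bibitem{Z} X. Zhou, {\em On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).

\end{thebibliography}

\end{document}
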